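# Private Information Retrieval with Client Preprocessing: The Optimal Storage–Time Tradeoff without Cryptography

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Private Information Retrieval (PIR) with client preprocessing under information-theoretic privacy. A server stores $K$ messages. A user reads them once, keeps a short secret state, and then retrieves an unlimited number of adaptively chosen messages. The product of the user's storage and the server's time per retrieval must be $\Omega(K)$, and this bound can be met up to logarithmic factors if one-way functions exist. Without assumptions, the best known single-server protocols need storage and time of about $K^{2/3}$. We close this gap in the exponent. For every $M$, we give a perfectly private single-server protocol with storage $K^{1+o(1)}/M$, server time $MK^{o(1)}$, and online communication $K^{o(1)}$. The server keeps the database unencoded. For $M=\sqrt K$, the storage and all costs of a retrieval are at most $K^{1/2+o(1)}$. With two servers, the total communication per retrieval falls to $K^{o(1)}$. The user's state consists of coded side information, and a query asks for a piece of it again with the demand's term re-randomized. Matching vectors, used as addresses rather than as coefficients, give each piece a short description.

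## I. Introduction

In Private Information Retrieval (PIR), a user fetches one of $K$ messages from a database without revealing which one [1]. With a single server and information-theoretic privacy, the whole database must be downloaded. With several servers the download can be small, but the servers still read $\Omega(K)$ messages per retrieval [2]. One remedy is to let several servers store an encoding of the database [2], [3]. Another, which is our subject, is to give the user secret side information.

Kadhe *et al.* [4] showed that $M$ messages, whose identities are hidden from the server, reduce the single-server download to $\lceil K/(M+1)\rceil$ messages. Heidarzadeh, Kazemi, and Sprintson [5] showed that one secret linear combination of $M$ messages does equally well. They also showed that downloading two combinations suffices when the demand lies in its support. In these works the side information is given for free and serves one retrieval.

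In *PIR with client preprocessing* [6], [7], the user creates the side information, pays for storing it, and renews it over an unlimited sequence of retrievals. The product of the storage and the server's time per retrieval is $\Omega(K)$ when the database is unencoded [8], [9]. For one server and information-theoretic privacy, the same is essentially true with communication in place of time [10]. Lower bounds of this kind extend to protocols that use cryptography as a black box [11]. Cryptographic protocols come within polylogarithmic factors of these bounds [12]–[14]. For example, Piano [13] attains storage and time $\tilde O(\sqrt K)$ from one-way functions.

It has remained open whether this tradeoff can be reached with no assumption. The statistically private two-server protocol of [7] supports only one retrieval per preprocessing. Ishai, Shi, and Wichs [10] gave the first information-theoretic single-server protocols in this model. Their protocols that are efficient in communication alone have linear server time, and their sublinear-time protocol has storage and time $\tilde O(K^{2/3})$. Singh, Wei, and Zikas [15] obtained time $\tilde O(\sqrt K)$ and storage $\tilde O(K^{1/2+1/N})$ with an even number $N\ge4$ of servers, and Ghoshal *et al.* [16] improved this multi-server approach. The obstacle is the description of the side information. The natural protocol holds $\sqrt K$ combinations of $\sqrt K$ messages each. Without pseudorandom functions, listing their supports takes as much space as the database.

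We show that the optimal tradeoff is attainable, up to a factor $K^{o(1)}$, with one server and perfect privacy. With a second server, the total communication per retrieval is also $K^{o(1)}$. For messages of $K^{\Omega(1)}$ bits, these factors become polylogarithmic. Table I compares the results.

**Table I.** Costs for one-bit messages and unlimited retrievals, without polylogarithmic factors.

| Protocol | Servers | Assumption | Storage | Server time | Online communication |
|---|---|---|---|---|---|
| [13] | 1 | one-way functions | $K^{1/2}$ | $K^{1/2}$ | $K^{1/2}$ |
| [10] | 1 | none | $K^{2/3}$ | $K^{2/3}$ | $K^{1/3}$ |
| [15] | $N\ge4$ | none | $K^{1/2+1/N}$ | $K^{1/2}$ | $K^{O(1/N)}$ |
| Theorem 1 | 1 | none | $K^{1/2+o(1)}$ | $K^{1/2+o(1)}$ | $K^{o(1)}$ |
| Theorem 2 | 2 | none | $K^{1/2+o(1)}$ | $K^{1/2+o(1)}$ | $K^{o(1)}$, also in total |

Our protocols resemble the Randomized Selection-and-Code protocols of [5], which contain two ideas. First, a user who knows a combination involving the demand can request it again with the demand's term changed at random, and subtract. Second, the user can randomize between several forms of the query, with probabilities that remove all dependence on the demand.

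Our user also requests and subtracts. To keep descriptions short, we use matching vectors [17], [18]. Shifting a random query by a matching vector is standard [19]. Cancelling the unwanted terms in a second characteristic is due to Dvir and Gopi [20]; see also [21]. In those protocols the inner products with the query determine coefficients, so a server touches every message. In ours they determine which messages are read. The support has one message per block, as in [22], [13], and the side information is renewed by streaming, as in [13], [10].

We also randomize the form of the query, to serve many demands from one table of side information. The user sometimes sends a decoy, with exactly the probability needed to make all queries independent and uniform. Accepting occasional failure for the sake of privacy, and then repeating, follows [7], [12].

## II. Problem Setup and Formulation

### A. Basic Notation

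We write $[n]=\{1,\dots,n\}$ and take logarithms to base 2. Entropy, mutual information, and the binary entropy function are denoted by $H$, $I$, and $h_2$. Messages are row vectors, and all other vectors are columns.

### B. Setup and Assumptions

Each of $N$ non-colluding servers stores messages $X_1,\dots,X_K\in\mathbb F_2^L$, where $K\ge4$ and $L\ge1$. The servers store nothing else. An answer is a deterministic function of the query and the messages.

In a *setup phase*, before any demand is known, the user interacts with the servers and computes a secret state. Rounds $t=1,2,\dots$ follow. In round $t$, the user is given a *demand index* $W_t\in[K]$ and sends one query to each server. It reads the answers as streams, updates its state, and outputs a message or a failure symbol $\bot$. The user can draw fresh uniform elements of $\mathbb F_3$, but any randomness needed later must be stored.

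### C. Privacy and Recoverability Conditions

A *demand rule for server $n$* chooses each $W_t$ as a function of the messages and of everything server $n$ received before round $t$. Fixed sequences of demands are a special case, and randomized rules are covered by averaging.

The *privacy condition* requires that, for every $n$ and every database, the sequence of queries received by server $n$ has the same distribution under all demand rules for server $n$.

The *recoverability condition with error $\varepsilon$* requires that, for every database, every demand rule for server 1, and every $t$, the output of round $t$ equals $X_{W_t}$ with probability at least $1-\varepsilon$.

A *protocol with error $\varepsilon$* is one that meets both conditions.

### D. Storage, Time, and Communication

The *storage* is the number of bits in the user's memory, including working memory. Time is measured on a random-access machine. Time and communication are counted per round, in the worst case. Traffic that follows a fixed schedule and serves only to renew the state is *background* communication. The rest is *online* communication.

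### E. Problem Statement

For $N=1$ and $N=2$, we ask which pairs of storage and server time are attainable, up to factors $K^{o(1)}$, and with how little communication.

## III. Main Results

Both protocols rest on two lemmas. The first is a form of the construction of [17], [18], with an additional independence property.

**Lemma 1.** *Let $k$ be the least positive integer with $k^k\ge K$, and let $P\le k$ be a power of 2. There are dimensions $a\le(k^2+1)^P$ and $b\le(k^2+1)^{3k/P}$, and vectors $f_i,g_i\in\mathbb F_2^a$ and $u_i,v_i\in\mathbb F_3^b$ for $i\in[K]$, such that:*

1. *$\langle f_i,g_i\rangle=1$ and $\langle u_i,v_i\rangle=1$ for all $i$;*
2. *for $i\ne i'$, at least one of $\langle f_i,g_{i'}\rangle$ and $\langle u_i,v_{i'}\rangle$ is zero;*
3. *for $i\neq i'$, the vectors $v_i$ and $v_{i'}$ are linearly independent.*

*Each vector can be computed from $i$ in time $(\log K)^{O(1)}$ per coordinate.*

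*Proof.* See Appendix A. ∎

Fix $1\le M\le K$, and let $B=\lceil K/M\rceil$. Let $w=3^d$ be the least power of 3 with $w\ge6B$, so that $w<18B$. Let $J\subset\mathbb F_3^d$ consist of the ternary expansions of $0,\dots,B-1$. Pad the database with zero messages and cut it into $M$ blocks of $B$ messages. We now index a message by a pair $(i,j)\in[M]\times J$. We set $X_{i,j}=0$ for $j\in\mathbb F_3^d\setminus J$.

A *key* is a matrix in $\mathcal R=\mathbb F_3^{d\times b}$. The key $R$ selects position $Rv_i$ in block $i$. Its *coded side information* is
$$
Y(R)=\sum_{i=1}^M g_i\,X_{i,Rv_i}\ \in\ \mathbb F_2^{a\times L}. \tag{1}
$$
Thus $Y(R)$ consists of $a$ linear combinations of at most $M$ messages. For an index $W=(i,j)$, let
$$
\mathcal R_W=\{R\in\mathcal R: Rv_i=j\}
$$
be the set of keys that select $W$.

**Lemma 2.** *Let $W=(i,j)$.*

*(a) The map $(R,\delta)\mapsto Q=R+\delta u_i^{\mathsf T}$ is a bijection from $\mathcal R_W\times\mathbb F_3^d$ onto $\mathcal R$.*

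*(b) For such $R$, $\delta$, and $Q$,*
$$
f_i^{\mathsf T}\big(Y(R)+Y(Q)\big)=X_{i,j}+X_{i,j+\delta}. \tag{2}
$$
*In particular, the left side equals $X_W$ whenever $j+\delta\notin J$.*

*(c) A uniform key lies in $\mathcal R_W$ with probability $1/w$. For $W'\ne W$, a uniform element of $\mathcal R_W$ lies in $\mathcal R_{W'}$ with probability at most $1/w$.*

*Proof.* For every block $i'$,
$$
Qv_{i'}=Rv_{i'}+\langle u_i,v_{i'}\rangle\,\delta. \tag{3}
$$
Taking $i'=i$ gives $Qv_i=j+\delta$. Hence the map in (a) has the inverse $\delta=Qv_i-j$, $R=Q-\delta u_i^{\mathsf T}$.

The left side of (2) equals
$$
\sum_{i'=1}^M\langle f_i,g_{i'}\rangle\big(X_{i',Rv_{i'}}+X_{i',Qv_{i'}}\big).
$$
Consider a term with $i'\ne i$. If its coefficient is nonzero, then $\langle u_i,v_{i'}\rangle=0$ by Lemma 1. By (3), its two messages then coincide and cancel over $\mathbb F_2$. The term with $i'=i$ is the right side of (2). This proves (b).

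The first claim in (c) follows from (a). For the second, let $W'=(i',j')$. If $i'=i$, then $\mathcal R_W$ and $\mathcal R_{W'}$ are disjoint. Otherwise $v_i$ and $v_{i'}$ are linearly independent, so $Rv_i$ and $Rv_{i'}$ are independent and uniform when $R$ is uniform. ∎

For a target error $2^{-\lambda}$, with $\lambda\ge1$ an integer, define the *overhead*
$$
\gamma=\lambda\,(a+b/L)\,(\log K)^c,
$$
where $c$ is a sufficiently large absolute constant. Note that $k\log k=(1+o(1))\log K$. Taking $P$ to be the largest power of 2 not exceeding $\sqrt k$ gives $a,b\le(k^2+1)^{6\sqrt k}$. Therefore
$$
\gamma\le\lambda\,2^{O(\sqrt{\log K\log\log K})}=\lambda K^{o(1)}\qquad\text{for every }L. \tag{4}
$$
If $L\ge K^\eta$ for a fixed $\eta\in(0,1]$, take instead the least power of 2 with $P\ge7/\eta$. For large $K$ we have $P\le k$ and $b\le K^{(6+o(1))/P}\le L$, so
$$
\gamma\le\lambda\,(\log K)^{O(1/\eta)}. \tag{5}
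$$

### A. One Server

**Theorem 1.** *For all $K,L,\lambda$ and $1\le M\le K$, there is a single-server protocol with error $2^{-\lambda}$ that has*

- *storage at most $\gamma(K/M)L$;*
- *server time at most $\gamma ML$ and user time at most $\gamma(M+K/M)L$;*
- *online communication at most $\gamma L$ and background communication $O(ML)$.*

*Its setup is one pass over the database, in time at most $\gamma KL$.*

*Conversely, a single-server protocol with error at most $1/32$, storage $s$, and answers of $D$ bits per round, where $L\le D\le KL/2$, satisfies $sD\ge KL^2/24$.*

The new part is achievability, which we prove with the *Keyed Selection-and-Code protocol* in Section IV-B. The converse is a version of a bound in [10]. Section IV-A proves it in our model for completeness.

**Remark 1.** The queries of the protocol depend only on the demands and the user's randomness. Their distribution is therefore unchanged if the server returns false answers. When the server is honest, the user never outputs a wrong message: every error is a declared failure.

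### B. Two Servers

**Theorem 2.** *For all $K,L,\lambda$ and $1\le M\le K$, there is a two-server protocol with error $2^{-\lambda}$ that has*

- *storage and user time at most $\gamma(K/M)L$;*
- *server time at most $\gamma ML$;*
- *total communication at most $\gamma L$.*

*Its setup takes communication at most $\gamma(K/M)L$ and time at most $\gamma KL$.*

*Conversely, consider a protocol with any number of servers, error at most $1/32$, and storage $s$. If the servers make at most $T$ message reads in total per round, where $1\le T\le K/16$, then $sT\ge KL/96$.*

Here the second server computes the side information for the user (Section V-B). The converse is again of a known type [7]–[9], and Section V-A gives a short proof.

**Remark 2.** Let $L=1$, $\lambda=\lceil\log^2K\rceil$, and $\alpha,\beta\in[0,1]$. By (4) and the two theorems, storage $K^{\alpha+o(1)}$ and server time $K^{\beta+o(1)}$ are simultaneously attainable if and only if $\alpha+\beta\ge1$. One server attains this whole region, and additional servers do not enlarge it.

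## IV. Proof of Theorem 1

### A. Converse

**Lemma 3.** *Under the assumptions of the converse in Theorem 1, $sD\ge KL^2/24$.*

*Proof.* Let the database $X$ be uniform, and let $t=\lfloor KL/(2D)\rfloor$. Then $1\le t\le K/2$ and $t\ge KL/(4D)$. Let $U$ be an independent uniform $t$-subset of $[K]$, whose elements are demanded in increasing order. Let $\Pi$ be the queries and answers of these $t$ rounds. Let $V$ consist of $U$, the state after the setup, and the user's later randomness. Then $I(X;V)\le s$.

Since $\Pi$ is determined by $V$ and the answers, $I(X;\Pi)\le s+tD$. By privacy, $U$ is independent of $(X,\Pi)$. Han's inequality states that a uniform $t$-subset of $K$ variables carries, on average, at least a fraction $t/K$ of their joint entropy. Hence
$$
H(X_U\mid\Pi,U)\ \ge\ \frac tK\,(KL-s-tD)\ \ge\ \frac{tL}2-\frac s2. \tag{6}
$$

Let $E$ be an item of $\Pi$, and let $\Pi'$ be the items before it. Then $E$ is a function of $(V,\Pi')$ or of $(X,\Pi')$. In both cases $I(X;V\mid\Pi',E)\le I(X;V\mid\Pi')$. By induction, $I(X;V\mid\Pi)\le s$. Since $U$ is part of $V$, it follows that $I(X_U;V\mid\Pi,U)\le s$.

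The outputs are functions of $(\Pi,V)$. By Fano's inequality,
$$
H(X_U\mid\Pi,V)\le t\big(h_2(1/32)+L/32\big)\le tL/4.
$$
Therefore $H(X_U\mid\Pi,U)\le s+tL/4$. Together with (6), this gives $s\ge tL/6\ge KL^2/(24D)$. ∎

### B. Achievability

By Lemma 2, a uniform key from $\mathcal R_W$ yields a uniform query, and its side information usually yields $X_W$. It is not enough, however, to take a stored key that selects the demand and then discard it. The remaining keys are less likely to select that demand, and later queries would expose this bias. Step 1 below removes the bias exactly.

Put $m=3w<54B$ and $\nu=\lambda+\lceil\log K\rceil$. A *table* is a list of $m$ pairs $(R_h,Y(R_h))$ with independent uniform keys. We group the rounds into *epochs* of $B$ rounds. Each epoch uses $\nu$ new independent tables, which are erased when it ends.

**Keyed Selection-and-Code (KSC) Protocol.** Number the rounds of the current epoch $1,\dots,B$. Consider round $t$, with demand $W_t=(i,j)$, and let
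$$
\mathcal F_t=\mathcal R_{W_t}\setminus\bigcup_{r<t}\mathcal R_{W_r}.
$$
This is the set of keys that select $W_t$ and no earlier demand of the epoch.

*Step 1:* For each table independently, the user draws a *decoy* $C$ uniformly from $\mathcal R_{W_t}$ and an independent uniform $\delta\in\mathbb F_3^d$.

- If $C\in\mathcal F_t$ and the table contains a key in $\mathcal F_t$, let $R^*$ be the first such key. The table is then called *active*.
- Otherwise, let $R^*=C$.

The user sets $Q=R^*+\delta u_i^{\mathsf T}$. The query consists of $t$ and the $\nu$ keys $Q$.

*Step 2:* The server returns $Y(Q)$ for each key $Q$ in the query.

*Step 3:* If $W_t$ was demanded earlier in the epoch, the user repeats the output recorded then. Otherwise, the user looks for an active table with $j+\delta\notin J$, and outputs $f_i^{\mathsf T}(Y(R^*)+Y(Q))$ for that table. If there is none, the output is $\bot$. The demand and the output are recorded until the epoch ends.

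*Renewal:* The tables of the next epoch are built by the following sequence of *tasks*.

1. For each $h\in[m]$, one task draws the $h$th key of every table and sets its sum to zero.
2. Then, for each block $i'=1,\dots,M$ in turn:
   - $B$ tasks each receive one message of block $i'$ into a buffer;
   - for each $h\in[m]$, one task adds $g_{i'}X_{i',R_hv_{i'}}$ to the $h$th sum of every table, where $R_h$ is that table's $h$th key.

There are $m+M(B+m)\le109MB$ tasks. The user performs the next $109M$ of them in each round until none remain, so the tables are ready in time. The messages needed in round $t$ form an interval that depends only on $t$, and the server appends them to its answer. In the setup phase, the whole sequence is run once to build the first tables.

**Example 1.** We illustrate one retrieval with $M=4$, $d=1$, and $J=\{0,1\}$, so that $K=8$. (The protocol would prescribe a larger $d$.) The following vectors have the three properties in Lemma 1.

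| $i$ | $f_i=g_i$ | $u_i$ | $v_i$ |
|---|---|---|---|
| 1 | $(1,0)$ | $(1,0)$ | $(1,0)$ |
| 2 | $(1,0)$ | $(0,1)$ | $(0,1)$ |
| 3 | $(0,1)$ | $(2,2)$ | $(1,1)$ |
| 4 | $(0,1)$ | $(2,1)$ | $(1,2)$ |

The key $R=(0,1)$ selects positions $0,1,1,2$ in the four blocks. Position 2 is empty, so $Y(R)$ has the rows $X_{1,0}+X_{2,1}$ and $X_{3,1}$.

Suppose that the demand is $(1,0)$ and $\delta=2$. Then $Q=(2,1)$, which selects positions $2,1,0,1$. The answer has the rows $X_{2,1}$ and $X_{3,0}+X_{4,1}$. The shift has also changed the selections in blocks 3 and 4, but $f_1$ discards the row that contains them. Adding the two first rows gives $X_{1,0}$.

For any other demand, exactly one pair $(R,\delta)$ produces the same $Q$. For the demand $(3,1)$, for instance, this pair is $R=(1,0)$, $\delta=2$.

**Lemma 4.** *Under every demand rule, the keys sent in Step 1, over all tables and rounds, are independent and uniform on $\mathcal R$. In each round, the output is the demanded message or $\bot$, and it is $\bot$ with probability at most $2^{-\lambda}$.*

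*Proof.* See Appendix B. ∎

**Lemma 5.** *The KSC protocol has the costs stated in Theorem 1.*

*Proof.* See Appendix B. ∎

Apart from the keys, the server receives only round numbers. Lemmas 3–5 therefore prove Theorem 1.

## V. Proof of Theorem 2

### A. Converse

**Lemma 6.** *Under the assumptions of the converse in Theorem 2, $sT\ge KL/96$.*

*Proof.* Let $X$ be uniform, and let $Z$ be the state after the setup. Put $t=\lceil K/(16T)\rceil$. Independently of $(X,Z)$, choose a uniform $t$-subset $U$ of $[K]$ and a uniform element $W$ of $U$. Run the first round with demand $W$.

By privacy, the set of messages read by any one server is independent of $W$. Summing over the servers, $X_W$ is read with probability at most $T/K\le1/16$. Given $W$, the set $U\setminus\{W\}$ is independent of the run. So a message indexed by this set is read with probability at most $T(t-1)/(K-1)\le1/8$.

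A party who knows $Z$, $U$, $W$, and $X_{[K]\setminus U}$ can simulate the round, giving up if a message in $U$ is read. It obtains $X_W$ except with probability at most $1/16+1/8+1/32<1/4$. By Fano's inequality,
$$
H(X_W\mid Z,U,W,X_{[K]\setminus U})\le h_2(1/4)+\tfrac14\log(2^L-1)\le\tfrac56L.
$$
Since $W$ is uniform in $U$, subadditivity of entropy gives
$$
tL-s\le H(X_U\mid Z,U,X_{[K]\setminus U})\le\tfrac56\,tL.
$$
Hence $s\ge tL/6\ge KL/(96T)$. ∎

### B. Achievability

**Two-Server KSC Protocol.** Steps 1–3 are run with server 1, and only the renewal changes. In each round, the user draws the next 54 keys of each table for the next epoch, stopping when the table has $m$ keys. It sends these keys to server 2, which returns $Y(R)$ for each key $R$. Since $m<54B$, the tables are ready in time. In the setup phase, the first tables are obtained from server 2 all at once.

**Lemma 7.** *The Two-Server KSC protocol satisfies the privacy condition, has error $2^{-\lambda}$, and has the costs stated in Theorem 2.*

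*Proof.* See Appendix C. ∎

Lemmas 6 and 7 prove Theorem 2.

## VI. Conclusion and Future Work

We determined the exponents of the storage–time tradeoff for information-theoretic PIR with client preprocessing on an unencoded database. They equal those attainable with one-way functions, and a single server suffices.

Two questions remain. First, for short messages our overhead is subpolynomial but not polylogarithmic. Any efficiently computable vectors of smaller dimension with the properties in Lemma 1 would reduce it. Two-server PIR with communication $2^{O((\log\log K)^2)}$ was recently announced [23], and we have not determined whether those techniques apply here.

Second, the user spends time about $K/M$ searching its tables. This exceeds the server's time when $M<\sqrt K$. With one-way functions the search can be avoided [14], [24]. We do not know how to avoid it unconditionally.

## Appendix A: Proof of Lemma 1

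Assign distinct words $z_i\in[k]^k$ to the indices $i\in[K]$. Let $p$ be a prime and $q$ a power of $p$. We use coordinates $(A,y)$, where $A\subseteq[k]$, $|A|<q$, and $y\in[k]^A$. Their number is
$$
\sum_{r<q}\binom kr k^r\le(k^2+1)^{q}.
$$
For a word $z$, define two vectors over $\mathbb F_p$:
$$
\phi_z(A,y)=(-1)^{|A|}\,\mathbf 1\{y(l)\ne z(l)\text{ for all }l\in A\},\qquad
\psi_z(A,y)=\mathbf 1\{y=z|_A\}.
$$
If $z$ and $z'$ differ in $\Delta$ places, then
$$
\langle\phi_z,\psi_{z'}\rangle=\sum_{r<q}(-1)^r\binom\Delta r. \tag{7}
$$
Write $\Delta=nq+\rho$ with $0\le\rho<q$. Over $\mathbb F_p$ we have $(1+x)^\Delta=(1+x^q)^n(1+x)^\rho$. Thus $\binom\Delta r\equiv\binom\rho r\pmod p$ for $r<q$. By the binomial theorem, (7) equals 1 if $q$ divides $\Delta$, and 0 otherwise.

Let $P'$ be the least power of 3 with $PP'>k$. Since $P\le k$, we have $3\le P'\le3k/P$. Define $(f_i,g_i)=(\phi_{z_i},\psi_{z_i})$ with $(p,q)=(2,P)$. Define $(u_i,v_i)=(\phi_{z_i},\psi_{z_i})$ with $(p,q)=(3,P')$. The bounds on $a$ and $b$ follow.

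Property 1 is the case $\Delta=0$. For $i\ne i'$ we have $0<\Delta\le k<PP'$. The coprime numbers $P$ and $P'$ cannot both divide $\Delta$, which gives property 2.

Every $v_i$ has entry 1 in the coordinate with $A=\emptyset$, and its coordinates with $|A|=1$ determine $z_i$. No two of these vectors are therefore proportional, which gives property 3.

Finally, the coordinates can be enumerated and evaluated in time polynomial in $k=O(\log K)$ each. ∎

## Appendix B: Proofs of Lemmas 4 and 5

### A. Proof of Lemma 4

We first treat a fixed sequence of demands, and then pass to demand rules.

*Distribution of the keys.* Consider one table $R_1,\dots,R_m$ in one epoch. Write $C_t,\delta_t,R_t^*,Q_t$ for its variables in round $t$. The sets $\mathcal F_1,\dots,\mathcal F_B$ are fixed and pairwise disjoint. Let $\mathcal F_0$ be the complement of their union. Give $R_h$ the label $\ell_h\in\{0,\dots,B\}$ for which $R_h\in\mathcal F_{\ell_h}$, and put $\Lambda=(\ell_1,\dots,\ell_m)$.

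Condition on any value of $\Lambda$. The keys remain independent, and $R_h$ is uniform on $\mathcal F_{\ell_h}$. The decoys and shifts keep their distribution and remain independent of the keys. We claim that $R_t^*$ is uniform on $\mathcal R_{W_t}$.

If no label equals $t$, then $R_t^*=C_t$ and the claim holds. This case includes repeated demands, for which $\mathcal F_t=\emptyset$.

Otherwise, let $h(t)$ be the first position with label $t$. A key $R\in\mathcal R_{W_t}\setminus\mathcal F_t$ is chosen exactly when $C_t=R$, which has probability $1/|\mathcal R_{W_t}|$. A key $R\in\mathcal F_t$ is chosen exactly when $C_t\in\mathcal F_t$ and $R_{h(t)}=R$. This has probability
$$
\frac{|\mathcal F_t|}{|\mathcal R_{W_t}|}\cdot\frac1{|\mathcal F_t|}=\frac1{|\mathcal R_{W_t}|}.
$$
The claim follows. Since $\delta_t$ is uniform and independent of $R_t^*$, Lemma 2(a) shows that $Q_t$ is uniform on $\mathcal R$.

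Given $\Lambda$, the key $Q_t$ is a function of $C_t$, $\delta_t$, and, if it exists, $R_{h(t)}$. Different rounds involve different positions $h(t)$. Hence $Q_1,\dots,Q_B$ are independent and uniform for every value of $\Lambda$. In other words,
$$
(Q_1,\dots,Q_B)\text{ is uniform on }\mathcal R^B\text{ and independent of }\Lambda. \tag{8}
$$
Different tables, in the same or in different epochs, use independent randomness. So all keys sent are independent and uniform.

*Probability of failure.* Suppose that $W_t=(i,j)$ is new in its epoch. Call a table *useful* in round $t$ if it is active and $j+\delta_t\notin J$. It is useful unless one of the following three events occurs.

1. The decoy $C_t$ is not in $\mathcal F_t$. By Lemma 2(c), this has probability at most $(t-1)/w\le1/6$.
2. We have $j+\delta_t\in J$. This has probability $B/w\le1/6$.
3. No label equals $t$. The bound for the first event says that $|\mathcal F_t|\ge\frac56|\mathcal R_{W_t}|$. So this event has probability at most $(1-\frac5{6w})^{3w}\le\exp(-5/2)<1/6$.

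These bounds also hold conditionally on $Q_1,\dots,Q_{t-1}$. For the first two events, the reason is that $(C_t,\delta_t)$ is fresh. The third event is determined by $\Lambda$, so (8) applies.

Call a round *bad* if its demand is new in its epoch and no table is useful. Conditioning on all keys sent earlier imposes a separate condition on the randomness of each table, so the tables remain independent. Hence, for every round,
$$
\mathbb P(\text{the round is bad}\mid\text{all keys sent earlier})\le2^{-\nu}. \tag{9}
$$

*Adaptive demands.* Fix the database and a demand rule, and now number the rounds from the start of the protocol. Let $\tau$ be any list of $\nu n$ keys, regarded as a candidate for the keys sent in the first $n$ rounds. Applying the rule to the prefixes of $\tau$ gives a fixed sequence of demands $W_1(\tau),\dots,W_{n+1}(\tau)$.

By induction on the rounds, an outcome of the user's randomness produces $\tau$ under the rule if and only if it produces $\tau$ under this fixed sequence. For such an outcome, the two runs also agree in round $n+1$. Thus $\tau$ has probability $|\mathcal R|^{-\nu n}$ under the rule, and (9) holds under the rule as well.

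By Lemma 2(b), a useful table yields the demanded message. Every output other than $\bot$ is therefore correct. An output $\bot$ requires a bad round in the current epoch. By (9), this has probability at most $B2^{-\nu}\le2^{-\lambda}$. ∎

### B. Proof of Lemma 5

Put $\kappa=(aL+b)(\log K)^{c'}$ for a sufficiently large absolute constant $c'$. Since $d=O(\log K)$, a key and its side information occupy at most $\kappa$ bits. By Lemma 1, each of the following takes time and space at most $\kappa$:

- computing $Rv_i$, and hence testing whether $R\in\mathcal R_W$;
- adding one term of (1) to a sum, or evaluating the left side of (2);
- drawing a key, or shifting one;
- drawing the pair $(C,\delta)$, by applying the inverse map of Lemma 2(a) to a uniform key.

The user holds $2\nu$ tables, one block, and at most $B$ recorded demands and outputs. Background messages are processed as they arrive. The storage is thus $O(\nu B\kappa)$.

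In Step 1, deciding whether $C\in\mathcal F_t$ takes at most $B$ membership tests. To search a table, the user keeps one bit per key, recording whether that key has selected an earlier demand of the epoch. Then $m$ tests find all its keys in $\mathcal F_t$ and update these bits. Steps 1 and 3 therefore take time $O(\nu B\kappa)$. Each renewal task takes time $O(\nu\kappa)$, so the user's time is $O(\nu(B+M)\kappa)$.

The server evaluates $\nu$ sums of $M$ terms and sends at most $109M$ background messages. Its time is $O(\nu M\kappa)$. The online communication is $O(\nu\kappa)$, and the setup takes time $O(\nu MB\kappa)$.

Since $B\le2K/M$ and $\nu=O(\lambda\log K)$, all the stated bounds hold when $c$ is large enough. ∎

## Appendix C: Proof of Lemma 7

Server 2 receives freshly drawn uniform keys on a fixed schedule. Their distribution is the same under every demand rule for server 2.

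The tables, and the keys sent to server 1, are generated exactly as in the KSC protocol. Lemma 4 therefore gives privacy for server 1 and recoverability with error $2^{-\lambda}$.

In a round, at most $55\nu$ keys are sent, and each is answered by one sum (1). With $\kappa$ as in the proof of Lemma 5, the communication is $O(\nu\kappa)$ and the server time is $O(\nu M\kappa)$. The storage and the user's time are $O(\nu B\kappa)$. The setup handles $\nu m$ keys, with communication $O(\nu B\kappa)$ and time $O(\nu MB\kappa)$. These are within the stated bounds. ∎
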